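\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\K}{\mathcal{K}}
\newcommand{\Kmu}{\mathcal{K}_\mu}
\newcommand{\Mmu}{M_\mu}
\newcommand{\Tmu}{T_\mu}
\newcommand{\dn}{{\downarrow}}
\newcommand{\adm}{\sqsubseteq}
\newcommand{\tr}[1]{\langle #1\rangle}
\newcommand{\acleq}{\operatorname{acl}^{\mathrm{eq}}}
\DeclareMathOperator{\MR}{MR}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\supp}{supp}

\title{Ample strongly minimal sets without groups}
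\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 1$ we construct a strongly minimal set which is $n$-ample but not $(n+1)$-ample, and we construct one which is $n$-ample for all $n$. None of them interprets an infinite group.
\end{abstract}

\section{Introduction}

Ampleness, introduced by Pillay \cite{Pi} and refined by Evans \cite{Ev}, measures how closely forking in a stable theory imitates the flags of a projective space. The $1$-ample theories are those which are not one-based, the $2$-ample ones are those which are not CM-trivial, and a stable theory interpreting an infinite field is $n$-ample for every $n$. Hrushovski's counterexample \cite{Hr1} to Zilber's conjecture is $1$-ample but not $2$-ample. So one could still hope that a sufficiently ample strongly minimal set has to interpret a field. The question whether ampleness of all degrees suffices is recorded in \cite{Te}.

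Much is known if finite rank is not required. Baudisch and Pillay \cite{BP} found an $\omega$-stable $2$-ample theory without fields, and Evans \cite{Ev} a stable theory without infinite groups which is $n$-ample for all $n$. Tent \cite{Te} and Baudisch, Martin-Pizarro and Ziegler \cite{BMZ} showed that the free pseudospace of dimension $n$ is $n$-ample but not $(n+1)$-ample. In finite rank the strongest result known to us is that of M\"uller and Tent \cite{MT}, who construct almost strongly minimal geometries which are $2$-ample but not $3$-ample, and who expect analogues in every degree. We prove the following.

\begin{theorem}\label{t:main}
\begin{enumerate}
\item For every $n\geq 1$ there is a strongly minimal theory in a finite relational language which is $n$-ample, is not $(n+1)$-ample and interprets no infinite group.
\item There is a strongly minimal theory in a countable relational language which is $n$-ample for all $n$ and interprets no infinite group.
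\end{enumerate}
\end{theorem}

Thus the ample hierarchy is strict for strongly minimal sets, and even its top level does not force the presence of a field.

We use Hrushovski's amalgamation method \cite{Hr1}, see also \cite{TZ}, Section~10.4. As in \cite{BP,Te,BMZ,MT}, ampleness is witnessed by a flag in an incidence geometry. From \cite{MT} we take the idea of a predimension which is a signed count of flags and is submodular only on a restricted family of sets. Unlike \cite{MT}, we give up the duality between points and hyperplanes and do not ask the residues to be generalized polygons. Our predimension has one summand for each level of the geometry, and each summand is a modular function of a downward closed set. The weights grow so fast that a gain at one level pays for all the resulting changes at lower levels. This allows an induction on the number of levels, which is carried out in Proposition~\ref{p:key}.

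\section{Construction of the geometry}

Fix $n\in\{1,2,\ldots\}\cup\{\infty\}$. Put $H=\{n+1\}$ if $n$ is finite and $H=\{2,3,\ldots\}$ otherwise. Our geometry will consist of a set $S$ and, for each $h\in H$, a partial order with $h$ levels. We begin with a single partial order, so we also fix $h$ for the moment.

An \emph{$h$-poset} is a partially ordered set $(P,\preceq)$ with a strictly increasing map $\lambda\colon P\to\{1,\ldots,h\}$, the \emph{level}. One may think of the elements of levels $1,2,3$ as points, lines and planes. A \emph{flag} is a chain in $P$.

\medskip\noindent
{\bf Notation}: For $X\subseteq P$ and $y\in P$ we put
\[\dn X=\{z\colon z\preceq x\text{ for some }x\in X\},\qquad \res(y)=\{z\colon z\prec y\},\]
\[X^{\leq t}=\{x\in X\colon\lambda(x)\leq t\},\qquad \dn_tX=\dn(X^{\leq t}),\qquad X_y=X\cap\res(y).\]
We write $\max X$ for the set of maximal elements of $X$, and call $X$ a \emph{down-set} if $X=\dn X$.

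\begin{definition}
A set $A\subseteq P$ is \emph{gated} if for every $z\in\dn A$ there is a least element $z^A$ in $\{a\in A\colon z\preceq a\}$.
\end{definition}

Equivalently, $A$ contains every maximal common lower bound of any two of its elements. So down-sets, flags and intersections of gated sets are gated. A subset of a gated set $B$ is gated in $B$ if and only if it is gated in $P$.

We define constants by $p_1=2$, $K_0=0$ and
\[p_{t+1}=2p_t^t+3,\qquad q_t=2K_{t-1}+2,\qquad K_t=K_{t-1}+q_tp_t^t.\]
Let $P$ be finite. For $t\leq h$ define integers $\omega_t(x)$ recursively by $\sum_{x\preceq y}\omega_t(x)=p_t^{\lambda(y)}$, and put
\[\varphi_t(X)=\sum_{x\in\dn X}\omega_t(x),\qquad \varphi_t(X/Z)=\varphi_t(X\cup Z)-\varphi_t(Z).\]
On down-sets $\varphi_t$ is \emph{modular}, i.e.\ $\varphi_t(X\cup Z)+\varphi_t(X\cap Z)=\varphi_t(X)+\varphi_t(Z)$. It is the only modular function on down-sets with value $0$ at $\emptyset$ and value $p_t^{\lambda(y)}$ at each $\dn y$.

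If $A$ is gated and $X$ is a down-set of $A$, then $z\in\dn X$ if and only if $z\in\dn A$ and $z^A\in X$. So $X\mapsto\dn X$ preserves intersections as well as unions. By uniqueness, it makes no difference whether $\varphi_t$ of a subset of $A$ is computed in $A$ or in $P$. Hence for gated $A$ and $k\leq h$ the number
\[\delta_k(A)=\sum_{t=1}^kq_t\,\varphi_t(A^{\leq t})\]
depends only on the isomorphism type of $A$. Note that $0\leq\delta_k(\{x\})\leq K_k$.

The sets on which $\delta_k$ will be submodular are the following.

\begin{definition}
A subset $A$ of a finite $h$-poset $P$ is \emph{admissible}, written $A\adm P$, if it is gated and for all $t\leq h$ and all down-sets $X\subseteq\dn_tA$ we have
\begin{equation}\label{e:adm}
\varphi_t(X)\geq\varphi_t(X\cap A)+|\max X\setminus A|.
\end{equation}
We call $P$ \emph{regular} if all singletons are admissible.
\end{definition}

Down-sets are admissible. If $P$ is regular, $\lambda(y)\leq t\leq h$ and $X\subseteq\res(y)$ is a down-set, then
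\begin{equation}\label{e:reg}
|\max X|\leq\varphi_t(X)\leq|\max X|\cdot p_t^{\lambda(y)-1}.
\end{equation}
The first inequality is (\ref{e:adm}) for $A=\{y\}$. It shows that $\varphi_t$ is nonnegative, hence subadditive, on the down-sets in $\res(y)$, and this gives the second.

\begin{lemma}\label{l:adm}
Let $P$ be a finite $h$-poset.
\begin{enumerate}
\item If $A\adm B\adm P$, then $A\adm P$. If $A\adm P$ and $B\supseteq A$ is gated, then $A\adm B$. In particular, gated subsets of regular posets are regular.
\item If $A,B\adm P$ and $C=A\cap B$, then every down-set $X\subseteq\dn_tA\cap\dn_tB$ satisfies
$\varphi_t(X)\geq\varphi_t(X\cap C)+|\max X\setminus C|$. In particular, $C\adm P$.
\item A gated set $A$ is admissible if and only if for all $a\in A$, all $t$ with $\lambda(a)\leq t\leq h$ and all down-sets $X\subseteq\res(a)$ we have
\begin{equation}\label{e:local}
\varphi_t(X/A_a)\geq|\max X\setminus\dn A_a|.
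\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
1. For the first claim apply (\ref{e:adm}) to $B$ and $X$, then inside $B$ to $A$ and $X\cap B$, and use $B\cap\max X\subseteq\max(X\cap B)$. For the second, note that a down-set $X$ of $B$ has the same maximal elements and the same intersection with $A$ as $\dn X$.

2. We use induction on $|X|$. The claim is trivial if $\max X\subseteq C$, so assume by symmetry that $\max X\not\subseteq A$. Then $X'=\dn(X\cap A)$ is a proper subset of $X$ with $X'\cap C=X\cap C$ and $A\cap\max X\subseteq\max X'$. Hence
\begin{align*}
\varphi_t(X)&\geq\varphi_t(X')+|\max X\setminus A|\\
&\geq\varphi_t(X\cap C)+|\max X'\setminus C|+|\max X\setminus A|\geq\varphi_t(X\cap C)+|\max X\setminus C|.
\end{align*}

3. Inequality (\ref{e:local}) is (\ref{e:adm}) for the down-set $X\cup\dn A_a$. Conversely, assume (\ref{e:local}) and let $X\subseteq\dn_tA$ be a down-set. For $a\in A$ let $F_a=\{z\colon z^A=a\}=\dn a\setminus\dn A_a$. Then $X\setminus\dn(X\cap A)$ is the disjoint union of the sets $X\cap F_a$ with $a\in A^{\leq t}\setminus X$, and it contains $\max X\setminus A$. For such $a$, the sum of $\omega_t$ over $X\cap F_a$ is $\varphi_t((X\cap\dn a)/A_a)$, which is at least $|F_a\cap\max X|$ by (\ref{e:local}). Summing over $a$ gives (\ref{e:adm}).
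\end{proof}

The next two lemmas describe two ways of enlarging gated sets.

\begin{lemma}\label{l:residue}
Let $A$ be gated, $a\in A$ and $j=\lambda(a)-1$, and let $Y$ be gated with $A_a\subseteq Y\subseteq\res(a)$. Then $A\cup Y$ is gated, and for $j\leq k\leq h$ we have
\[\delta_k(A\cup Y)-\delta_k(A)=\delta_j(Y)-\delta_j(A_a).\]
\end{lemma}

\begin{proof}
If $z\in\dn Y$, then $z^A=a$ or $z^A\in A_a\subseteq Y$, and in both cases $z^Y\preceq z^A$. So $A\cup Y$ is gated. For $t>j$ we have $\dn_t(A\cup Y)=\dn_tA$. For $t\leq j$, every $z\in\dn_tY\cap\dn_tA$ satisfies $z^A\preceq a$ and $\lambda(z^A)\leq t$, whence $\dn_tY\cap\dn_tA=\dn_tA_a$. Now use modularity.
\end{proof}

\begin{lemma}\label{l:glue}
Suppose $P=P^{\leq k}$. Let $A,B$ be gated, $N=\dn(A\cup B)$ and $D=\dn A\cap\dn B$. Let $Y'\subseteq N^{\leq k-1}$ be a gated set containing $(A\cup B\cup\max D)^{\leq k-1}$. Then $Y=Y'\cup A\cup B$ is gated and $\delta_k(Y)=\delta_{k-1}(Y')+q_k\varphi_k(N)$.
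\end{lemma}

\begin{proof}
Let $y_1,y_2\in Y$ be incomparable and $z\preceq y_1,y_2$. We claim that there is $y'\in Y'$ with $z\preceq y'\preceq y_1$. By symmetry this gives $z\preceq z^{Y'}\preceq y_1,y_2$, so $Y$ is gated. The formula is then clear.

The claim is trivial if $y_1\in Y'$. So we may assume that $y_1$ has level $k$ and lies in $A$. If another element of $A$ lies above $z$, then $z^A\prec y_1$ and we take $y'=z^A$. Otherwise choose $w\in A\cup B$ with $y_2\preceq w$. Then $w\neq y_1$, so $w\in B$ and $z\in D$. Choose $m\in\max D$ above $z$. As $y_1$ is the only element of $A$ above $z$, we have $m\preceq y_1$. If $m\prec y_1$, take $y'=m$. If $m=y_1$, then $y_1\in B$. Since $z^B\preceq y_1,w$, we get $z^B\prec y_1$ and take $y'=z^B$.
\end{proof}

We now come to the central estimate. Submodularity for $k$ levels gives a sparseness property for $k$ levels, and this in turn gives admissibility for $k+1$ levels.

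\begin{proposition}\label{p:key}
Let $k\leq h$ and let $P=P^{\leq k}$ be a finite regular $h$-poset. For $X\subseteq P$ put $d_k(X)=\min\{\delta_k(Y)\colon Y\supseteq X\text{ gated}\}$. Let $A$ be gated and $e=\delta_k(A)-d_k(A)$.
\begin{enumerate}
\item If $e=0$, then $A\adm P$.
\item If $A,B\adm P$ and $C=A\cap B$, then $d_k(A\cup B)\leq\delta_k(A)+\delta_k(B)-\delta_k(C)$. If equality holds, then $\dn_tA\cap\dn_tB=\dn_tC$ for all $t\leq k$.
\item Let $x_1,\ldots,x_r\notin\dn A$ be pairwise incomparable, and put $D_i=\dn x_i\cap\dn(A\cup\{x_1,\ldots,x_{i-1}\})$ and $m_i=|\max D_i|$. Then \[m_1+\dots+m_r\leq(2p_k^k+1)r+e.\]
\item If $k<t\leq h$ and $X$ is a down-set, then $\varphi_t(X/A)\geq 2|\max X\setminus\dn A|-p_t^ke$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=0$ the poset is empty. Let $k\geq1$ and write $K=K_{k-1}$.

1. Let $a\in A$ and $j=\lambda(a)-1<k$. By Lemma~\ref{l:residue} we have $\delta_j(A_a)=d_j(A_a)$ in the poset $\res(a)$. So 4.\ for $j$ gives (\ref{e:local}), and $A\adm P$ by Lemma~\ref{l:adm}.

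We prepare the remaining parts as follows. Let $B$ be gated, and put $C=A\cap B$, $N=\dn(A\cup B)$ and $D=\dn A\cap\dn B$. Let $d'$ be the function $d_{k-1}$ of the poset $N^{\leq k-1}$. In this poset
\begin{equation}\label{e:one}
d'(X\cup\{x\})\leq d'(X)+K.
\end{equation}
Indeed, a gated set realizing the minimum $d'(X)$ is admissible by 1.\ for $k-1$. If it does not contain $x$, we apply 2.\ for $k-1$ to this set and $\{x\}$. The elements of $\max D\setminus C$ have level less than $k$, so we can add them one at a time using (\ref{e:one}). By Lemma~\ref{l:glue} we obtain a gated set $Y\supseteq A\cup B$ with $\dn Y=N$ and
\begin{equation}\label{e:glue}
\delta_k(Y)\leq d'\bigl((A\cup B)^{\leq k-1}\bigr)+K|\max D\setminus C|+q_k\bigl(\varphi_k(A)+\varphi_k(B)-\varphi_k(D)\bigr).
\end{equation}

2. By Lemma~\ref{l:adm}, the sets $A^{\leq k-1}$ and $B^{\leq k-1}$ are admissible in $N^{\leq k-1}$, and $\varphi_k(D)\geq\varphi_k(C)+|\max D\setminus C|$. So (\ref{e:glue}) and 2.\ for $k-1$ give
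\[\delta_k(Y)\leq\delta_k(A)+\delta_k(B)-\delta_k(C)-(q_k-K)|\max D\setminus C|.\]
As $q_k>K$, the inequality follows. Equality forces $D=\dn C$, and it also forces equality in 2.\ for $k-1$. This gives the last assertion.

3. Put $\beta=2p_k^k+1$. We apply (\ref{e:glue}) with $B=\{x_1\}$. Here $D=D_1\subseteq\res(x_1)$, so $\varphi_k(D)\geq m_1$ by (\ref{e:reg}). By (\ref{e:one}) the first term on the right is at most $\delta_{k-1}(A)+K$. Since $K\leq q_k/2$, we get
\[\delta_k(Y)-\delta_k(A)\leq K(m_1+1)+q_k(p_k^k-m_1)\leq\frac{q_k}2(\beta-m_1).\]
As $\dn Y=\dn(A\cup\{x_1\})$, we can repeat this with $Y$ and $x_2$, and so on. The last set obtained is a gated superset of $A$, so $-e\leq\frac{q_k}2\sum_i(\beta-m_i)$. Since $q_k\geq2$, the claim follows.

4. Enumerate $\max X\setminus\dn A$ as $x_1,\ldots,x_r$ with nonincreasing levels, and use the notation of 3. Put $w_i=p_t^{\lambda(x_i)-1}$, so $p_t^k\geq w_1\geq\dots\geq w_r\geq1$. By 3., every partial sum $\sum_{i\leq j}(m_i-\beta)$ is at most $e$. Summation by parts yields $\sum_iw_i(m_i-\beta)\leq p_t^ke$. By modularity and (\ref{e:reg}),
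\[\varphi_t(X/A)=\sum_i\bigl(p_t^{\lambda(x_i)}-\varphi_t(D_i)\bigr)\geq\sum_iw_i(p_t-m_i)\geq(p_t-\beta)\sum_iw_i-p_t^ke.\]
Finally $p_t\geq p_{k+1}=\beta+2$.
\end{proof}

We now add the set which will become strongly minimal. A \emph{geometry} consists of a set $S$, an $h$-poset $P_h$ for each $h\in H$, and a set $E$ of \emph{edges} between $S$ and $\bigcup_hP_h$. We view it as a many-sorted relational structure, with one sort for $S$ and one for each level of each $P_h$. Sorts may be empty. A subset is gated or admissible if its intersection with each $P_h$ is, and a finite geometry is regular if each $P_h$ is. For a finite gated set $A$ with edge set $E_A$ we put
\[\delta(A)=|A\cap S|-|E_A|+\sum_{h\in H}\delta_h(A\cap P_h).\]
A subset $A$ of a finite geometry $B$ is \emph{strong}, written $A\leq B$, if it is gated and $\delta(Y)\geq\delta(A)$ for all gated $Y$ with $A\subseteq Y\subseteq B$.

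\begin{definition}
Let $B,C$ be geometries such that $A=B\cap C$ is a gated substructure of both. The \emph{free amalgam} $B\otimes_AC$ is the geometry on $B\cup C$ which extends $B$ and $C$, has no further edges, and in which $b\in B$ and $c\in C$ are comparable exactly if $b\preceq a\preceq c$ or $c\preceq a\preceq b$ for some $a\in A$. We call a union $B\cup C$ inside some geometry \emph{free} if it is equal to $B\otimes_{B\cap C}C$.

For finite $A\subseteq B$, the \emph{support} $\supp(B/A)$ is the set of $a\in A$ for which there is $b\in B\setminus A$ such that $a,b$ are joined by an edge or one of them covers the other in $B$.
\end{definition}

By refining $a\prec b$ or $b\prec a$ to a chain of covers we see the following. If $A$ and $A'$ are gated in $B$ and $\supp(B/A)\subseteq A'\subseteq A$, then
\begin{equation}\label{e:split}
B=A\otimes_{A'}\bigl(A'\cup(B\setminus A)\bigr).
\end{equation}

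\begin{lemma}\label{l:free}
Let $D=B\otimes_AC$ be finite.
\begin{enumerate}
\item $B$ and $C$ are gated in $D$, and $\delta(D)=\delta(B)+\delta(C)-\delta(A)$.
\item If $A\adm B$, then $C\adm D$. If $A\leq B$, then $C\leq D$.
\item $\supp(D/C)=\supp(B/A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The elements of $C$ above $z\in B$ are exactly those above $z^A$. So $C$ is gated, and likewise $B$. For a down-set $X$ in one of the posets of $D$ we have
\begin{equation}\label{e:add}
\varphi_t(X)=\varphi_t(X\cap B)+\varphi_t(X\cap C)-\varphi_t(X\cap A).
\end{equation}
Indeed, the right hand side is modular in $X$, so it suffices to check this for $X=\dn y$, say with $y\in C$. In this case $X\cap B$ is the down-set of $B$ generated by $X\cap A$, so the first and third terms cancel. The formula for $\delta$ follows by taking for $X$ the set of all elements of level at most $t$.

2. If $X\subseteq\dn_tC$ is a down-set, then $X\cap B\subseteq\dn_tA$. So (\ref{e:add}) and $A\adm B$ give
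\[\varphi_t(X)-\varphi_t(X\cap C)\geq|\max(X\cap B)\setminus A|\geq|\max X\setminus C|.\]
For the second claim, a gated set $Y\supseteq C$ equals $(Y\cap B)\otimes_AC$, and 1.\ applies.

3. If $c\in C$ and $b\in B\setminus A$ are comparable, then some element of $A$ lies weakly between them. Hence one covers the other in $D$ if and only if $c\in A$ and one covers the other in $B$.
\end{proof}

\begin{lemma}\label{l:submod}
Let $N$ be a finite regular geometry, and put $d(X)=\min\{\delta(Y)\colon X\subseteq Y\subseteq N,\ Y\text{ gated}\}$.
\begin{enumerate}
\item If $A\leq N$, then $A\adm N$.
\item If $A,B\adm N$, then $d(A\cup B)\leq\delta(A)+\delta(B)-\delta(A\cap B)$. If equality holds, then $A\cup B$ is free and strong in $N$.
\item If $A\leq N$, $B\adm N$ and $\delta(B)=\delta(A\cap B)$, then $A\cup B$ is free and strong in $N$.
\item If $A\leq N$ and $B\adm N$, then $A\cap B\leq B$.
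\item The relation $\leq$ is transitive, and intersections of strong sets are strong.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Enlarging $A\cap P_h$ does not remove edges. So $\delta_h(A\cap P_h)=d_h(A\cap P_h)$, and Proposition~\ref{p:key}.1 applies.

2. Put $C=A\cap B$. Enlarge $A\cup B$ in each $P_h$ to a gated set with least possible $\delta_h$. The result has at least $|E_A|+|E_B|-|E_C|$ edges, so the inequality follows from Proposition~\ref{p:key}.2. Suppose that equality holds. Then there is no edge between $A\setminus C$ and $B\setminus C$, and in each $P_h$ we have $\dn_tA\cap\dn_tB=\dn_tC$ for all $t$. Let $z\in\dn A\cap\dn B$, and let $t$ be the larger of the levels of $z^A$ and $z^B$. There is $c\in C^{\leq t}$ above $z$. As $z^A,z^B\preceq c$, one of them equals $c$. So $z^A$ and $z^B$ are comparable, which shows that $A\cup B$ is gated. If $z\in A$, we get $z^B=c\in C$, and symmetrically for $z\in B$. So $A\cup B$ is free. By Lemma~\ref{l:free} we now have $\delta(A\cup B)=d(A\cup B)$.

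3. Since $\delta(A)\leq d(A\cup B)$, equality holds in 2.

4. Choose a gated set $Y$ with $A\cap B\subseteq Y\subseteq B$ and $\delta(Y)$ minimal. Then $Y\leq B$, so $Y\adm N$. By 2.\ we have $\delta(A)\leq d(A\cup Y)\leq\delta(A)+\delta(Y)-\delta(A\cap B)$.

5. Let $A'\leq A\leq N$, and choose a gated $Y\supseteq A'$ with $\delta(Y)$ minimal. Then $Y\adm N$, so $\delta(Y)\geq\delta(A\cap Y)\geq\delta(A')$ by 4. The second claim follows from the first and 4.
\end{proof}

\begin{definition}
Let $\K^{fin}$ be the class of finite regular geometries $B$ with $\emptyset\leq B$. Let $\K$ be the class of geometries in which every finite subset lies in a gated subset belonging to $\K^{fin}$.
\end{definition}

Note that $\K^{fin}$ is closed under gated subsets. For $M\in\K$ and a finite gated $A\subseteq M$, we write $A\adm M$ or $A\leq M$ if the relation holds in every finite gated superset of $A$. Since $\delta$ takes values in $\mathbb N$, every finite $X\subseteq M$ lies in a finite strong set. There is a smallest one, $\cl(X)$, and $d(X)=\delta(\cl(X))$. We put $d(X/Y)=d(X\cup Y)-d(Y)$. Lemmas~\ref{l:adm} and~\ref{l:submod} apply to finite subsets of $M$, as we can work in a large finite strong subset. For $M\subseteq N$ in $\K$ we write $M\leq N$ if every finite strong subset of $M$ is strong in $N$. In this case a finite subset of $M$ is admissible in $M$ if and only if it is admissible in $N$.

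\begin{corollary}\label{c:amalgK}
Let $M\in\K$, $A\adm M$ and $A\leq B\in\K^{fin}$. Then $N=M\otimes_AB$ is in $\K$, and $M\leq N$ and $B\adm N$. If $M\leq M'$, then $N\leq M'\otimes_AB$.
\end{corollary}

\begin{proof}
Suppose first that $M$ is finite. By Lemma~\ref{l:free} we have $B,M\adm N$, so $N$ is regular. Also $\emptyset\leq M\leq N$, so $N\in\K^{fin}$. For finite $M'$ the last claim follows from $M'\otimes_AB=M'\otimes_MN$. In general, $N$ is therefore a directed union, along strong embeddings, of the geometries $M_0\otimes_AB$ with $A\subseteq M_0\leq M$ finite. All claims pass to this union.
\end{proof}

In contrast to being strong, being admissible is a first order condition.

\begin{lemma}\label{l:definable}
The class $\K$ is elementary. For each $A\in\K^{fin}$ there is a formula which expresses in every $M\in\K$ that a tuple enumerates an admissible copy of $A$.
\end{lemma}

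\begin{proof}
In a member of $\K^{fin}$ we have $d_h\geq0$. So by Proposition~\ref{p:key}.3, applied with $A$ a singleton and $r=1$, two elements of $P_h$ have at most $2p_h^h+1+K_h$ maximal common lower bounds. The same bound then holds in all of $\K$. In any geometry satisfying these bounds, an $r$-element subset of $P_h$ lies in a gated set whose size is bounded in terms of $r$ and $h$, because adjoining maximal common lower bounds produces nothing new after $h$ rounds. Thus $\K$ is axiomatized by the bounds together with the statements that no finite geometry outside $\K^{fin}$ occurs as a gated subset.

Now let $A\subseteq M$ be gated and suppose that (\ref{e:local}) fails for $a\in A\cap P_h$, $t$ and $X$ in some finite gated superset of $A$. We may assume that $X$ is generated by $r$ pairwise incomparable elements outside $\dn A_a$. Put $j=\lambda(a)-1$. By Lemma~\ref{l:residue} and $d_h\geq0$, the number $e=\delta_j(A_a)-d_j(A_a)$, computed in $\res(a)$, is at most $\delta_h(A\cap P_h)$. Proposition~\ref{p:key}.4 gives $r>\varphi_t(X/A_a)\geq2r-p_h^he$. So $r$ is bounded in terms of the isomorphism type of $A$. Hence if admissibility fails, it fails in a gated superset of bounded size.
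\end{proof}

It remains to collapse. An extension $A\leq B\in\K^{fin}$ is \emph{$0$-minimal} if $A\neq B$, $\delta(A)=\delta(B)$ and there is no $Y\leq B$ with $A\subsetneq Y\subsetneq B$. The pair $(A,B)$ is \emph{simple} if moreover no proper admissible subset of $A$ contains $\supp(B/A)$.

\begin{lemma}\label{l:simple}
If $A\leq B$ is $0$-minimal, then $B=A\otimes_{A^*}B^*$ for a simple pair $(A^*,B^*)$ with $A^*\adm A$.
\end{lemma}

\begin{proof}
Let $A^*$ be the least admissible subset of $A$ containing $\supp(B/A)$, and put $B^*=A^*\cup(B\setminus A)$. Then $B=A\otimes_{A^*}B^*$ by (\ref{e:split}). For gated $Y$ with $A^*\subseteq Y\subseteq B^*$ we have $B=(A\otimes_{A^*}Y)\otimes_YB^*$. So $A\cup Y$ is gated in $B$ and $\delta(A\cup Y)-\delta(A)=\delta(Y)-\delta(A^*)$. It follows that $A^*\leq B^*$ is $0$-minimal. Its support is $\supp(B/A)$ by Lemma~\ref{l:free}.
\end{proof}

For a simple pair $(A,B)$, let $B^{(m)}\in\K^{fin}$ be the free amalgam of $m$ copies of $B$ over $A$. The base $A$ and all unions of copies are strong in $B^{(m)}$ and have predimension $\delta(A)$.

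We fix a function $\mu$ from the isomorphism types of simple pairs to $\mathbb N$ such that $\mu(A,B)-2\delta(A)$ is positive and takes each value only finitely often. The use of a finite-to-one $\mu$ goes back to \cite{Hr2}.

\begin{definition}
A \emph{forbidden configuration} in $M\in\K$ is an admissible subset isomorphic to $B^{(\mu(A,B)+1)}$ for a simple pair $(A,B)$. Let $\Kmu$ be the class of $M\in\K$ without forbidden configurations.
\end{definition}

This class is elementary by Lemma~\ref{l:definable}. It is closed under finite admissible subsets and under unions of $\leq$-chains.

\begin{lemma}\label{l:copies}
Let $(A,B)$ be simple, let $F=B^{(m)}$ consist of the copies $B_1,\ldots,B_m$, and let $G\leq F$.
\begin{enumerate}
\item If $A\subseteq G$, then $G\cap B_i$ is $A$ or $B_i$ for each $i$.
\item If $A\not\subseteq G$, then $G\cap B_i\subseteq A$ for all but at most $\delta(A)$ indices $i$.
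\end{enumerate}
\end{lemma}

\begin{proof}
The first claim holds because $G\cap B_i\leq B_i$. For the second put $F_i=A\cup B_1\cup\dots\cup B_i$ and $G_i=G\cap F_i$. These sets are strong in $F$, so $0\leq\delta(G_0)\leq\dots\leq\delta(G_m)\leq\delta(A)$. It therefore suffices to show that $\delta(G_i)=\delta(G_{i-1})$ implies $G_i=G_{i-1}$.

Suppose not. By Lemma~\ref{l:submod}.3 the union $F_{i-1}\cup G_i$ is free and strong, so by 1.\ it equals $F_i$. By Lemma~\ref{l:free},
\[\supp(B_i/A)=\supp(F_i/F_{i-1})=\supp(G_i/G_{i-1})\subseteq G.\]
As $G\cap A$ is admissible and the pair is simple, we get $A\subseteq G$, a contradiction.
\end{proof}

\begin{lemma}\label{l:main}
Let $M\in\Kmu$, let $(A,B)$ be simple with $A\adm M$, and let $F$ be a forbidden configuration in $N=M\otimes_AB$ for the simple pair $(A',B')$, with base $A'$. Then one of the following holds:
\begin{enumerate}
\item $A'=A$, one of the copies in $F$ is $B$, and the others lie in $M$;
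\item $A'\not\subseteq M$ and $\mu(A',B')<\delta(A')+|B\setminus A|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary~\ref{c:amalgK} we may assume that $M$ is finite. We have $F\cap M\leq F$. If $A'\not\subseteq M$, then by Lemma~\ref{l:copies} at least $\mu(A',B')+1-\delta(A')$ copies $B'_i$ satisfy $B'_i\setminus A'\subseteq B\setminus A$. These sets are nonempty and disjoint, so 2.\ holds.

Suppose $A'\subseteq M$. Since $F\not\subseteq M$, some copy $B'_i$ meets $M$ exactly in $A'$. By Lemma~\ref{l:submod}.3 the union $M\cup B'_i$ is free and strong in $N$. Its intersection with $B$ is strong in $B$ and properly contains $A$, so it is $B$. Thus $N=M\otimes_{A'}B'_i$ and $\supp(B/A)=\supp(N/M)=\supp(B'_i/A')$. Since $A\cap A'$ is admissible and both pairs are simple, we get $A=A'$. Hence $B'_i=B$ and 1.\ holds.
\end{proof}

\begin{theorem}\label{t:amalgam}
Let $M,B\in\Kmu$, where $A\leq M$ and $A\leq B$ is $0$-minimal. If $M\otimes_AB\notin\Kmu$, then $B$ embeds strongly into $M$ over $A$.
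\end{theorem}

\begin{proof}
Again we may assume that $M$ is finite. Both $M$ and $B$ are strong in $N=M\otimes_AB$. Let $F\subseteq N$ be a forbidden configuration with base $A'$. It is the union of its strong subsets $F\cap M$ and $F\cap B$, and it has more than $2\delta(A')$ copies. By Lemma~\ref{l:copies} we must have $A'\subseteq M$ or $A'\subseteq B$.

Suppose $A'\subseteq B$. Since $F\not\subseteq B$, some copy $B'$ meets $B$ exactly in $A'$, and $B\cup B'$ is free by Lemma~\ref{l:submod}.3. So $\supp(B'/A')=\supp((B\cup B')/B)$. This set lies in $A$, because $B'\setminus B\subseteq M\setminus A$. By simplicity $A'\subseteq A$.

So in either case $A'\subseteq M$. Write $N=M\otimes_{A^*}B^*$ using Lemma~\ref{l:simple}. By Lemma~\ref{l:main} we have $A'=A^*$, one copy in $F$ is $B^*$, and the others lie in $M$. As above some copy $B'$ meets $B$ exactly in $A^*$. This copy lies in $M$. By Lemma~\ref{l:submod}.3 the set $A\cup B'$ is strong in $M$ and equals $A\otimes_{A^*}B'$, which is isomorphic to $B$ over $A$.
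\end{proof}

\section{Model theoretic properties of the geometry}

We consider the class of geometries $M$ such that
\begin{enumerate}
\item $M\in\Kmu$;
\item $S$ is infinite;
\item $M\otimes_AB\notin\Kmu$ whenever $(A,B)$ is a simple pair and $A\adm M$.
\end{enumerate}

\begin{proposition}\label{p:models}
These conditions are expressed by a first order theory $\Tmu$. Every countable $M\in\Kmu$ with $S$ infinite is strong in a model of $\Tmu$.
\end{proposition}

\begin{proof}
Fix a simple pair $(A,B)$. The condition $A\adm M$ is first order by Lemma~\ref{l:definable}. By Lemma~\ref{l:main} and the choice of $\mu$, there is a finite list, independent of $M\in\Kmu$, of the types of forbidden configurations which can occur in $M\otimes_AB$. This geometry lies in $\K$, so the occurrence of one of them is a first order property of $M\otimes_AB$. Now $M\otimes_AB$ arises from $M$ by adding finitely many elements whose relations to $M$ are uniformly definable over $A$. So this property translates into a first order property of the tuple $A$ in $M$.

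For the second claim, let $(A,B)$ be simple with $A\adm M$. Replace $M$ by $M\otimes_AB$ for as long as the result stays in $\Kmu$. This stops, since $B^{(m)}\adm M\otimes_AB^{(m)}$. We then have $M\otimes_AB\notin\Kmu$, and by Corollary~\ref{c:amalgK} this remains true in all strong extensions. The union of a countable $\leq$-chain in which every such pair is eventually treated is a model of $\Tmu$.
\end{proof}

The \emph{neighbours} of an element $x\notin S$ are the elements of $S$ joined to it by an edge.

\begin{lemma}\label{l:neighbours}
In a model of $\Tmu$, every $x\notin S$ has finitely many neighbours, and their number depends only on the sort of $x$. If $\bar s$ is the set of these neighbours, then $x\in\cl(\bar s)$ and $d(\bar s/x)=0$, and no other element of the sort of $x$ has the same neighbours.
\end{lemma}

\begin{proof}
The set $\{x\}$ and its extension by one neighbour form a simple pair. Let $m>2\delta(\{x\})$ be its $\mu$-value. For this pair the second case of Lemma~\ref{l:main} is impossible. So by Axiom~3 the element $x$ has at least $m$ neighbours. It has no more, since $x$ together with any finite set of neighbours is admissible. Adding $\bar s$ to $\cl(x)$ does not increase $\delta$, so $d(\bar s/x)=0$.

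If $x\notin A=\cl(\bar s)$, then Lemma~\ref{l:submod}.2 for $A$ and $\{x\}\cup\bar s$ gives $d(A\cup\{x\})\leq\delta(A)+\delta(\{x\})-m<\delta(A)$, which is absurd. If $y\neq x$ has the same sort and the same neighbours, then the same lemma for $\{x\}\cup\bar s$ and $\{y\}\cup\bar s$ gives $d(\{x,y\}\cup\bar s)\leq2\delta(\{x\})-m<0$, which is again absurd.
\end{proof}

Being strong is expressed by a set of formulas. So $\cl$ and $d$ are preserved by automorphisms and in elementary extensions.

\begin{lemma}\label{l:alg}
Let $X,Y$ be finite subsets of a model $M$ of $\Tmu$. If $d(X/Y)=0$, then $X\subseteq\acl(Y)$.
\end{lemma}

\begin{proof}
We may assume that $M$ is sufficiently saturated and homogeneous. The finite set $\cl(Y)$ is invariant over $Y$, and $\cl(X\cup Y)$ is reached from it by a chain of $0$-minimal extensions which are strong in $M$. So it suffices to show that a $0$-minimal extension $A\leq B\leq M$ has finitely many conjugates over $A$.

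Let $B_1,\ldots,B_m$ be conjugates which are distinct as sets. By minimality they intersect pairwise in $A$. By Lemma~\ref{l:submod}.3 and induction, their union is strong and is their free amalgam over $A$. In the notation of Lemma~\ref{l:simple} it is $A\otimes_{A^*}(B^*)^{(m)}$, in which $(B^*)^{(m)}$ is admissible. Hence $m\leq\mu(A^*,B^*)$.
\end{proof}

\begin{theorem}\label{t:strmin}
The theory $\Tmu$ is complete, and isomorphisms between finite strong subsets of its models are elementary. The sort $S$ is strongly minimal, and $\MR(X/Y)=d(X/Y)$ for all finite sets $X,Y$.
\end{theorem}

\begin{proof}
Let $M,M'$ be $\omega$-saturated models, and let $f\colon A\to A'$ be an isomorphism between finite strong subsets. We show that $f$ extends to such an isomorphism whose domain contains a given $s\in S$.

Suppose $d(s/A)=0$. Then $\cl(As)$ is reached from $A$ by $0$-minimal steps, so we need only treat a $0$-minimal extension $A\leq B\leq M$. Identify $A$ with $A'$. By Lemma~\ref{l:simple} and Axiom~3 we have $M'\otimes_AB\notin\Kmu$. So Theorem~\ref{t:amalgam} provides the extension.

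Suppose $d(s/A)>0$. Since $\delta(As)\leq\delta(A)+1$, we have $d(s/A)=1$, the set $As$ is strong, and there is no edge between $s$ and $A$. Choose $s'\in S(M')\setminus\acl(A')$. By Lemma~\ref{l:alg} we have $d(s'/A')>0$, so the same holds for $s'$ over $A'$, and we may map $s$ to $s'$.

By Lemma~\ref{l:neighbours} every element lies in the closure of finitely many elements of $S$. So the isomorphisms between finite strong subsets form a back-and-forth system, which contains the empty map. This proves the first sentence. It also shows that all $s\in S$ with $d(s/A)=1$ have the same, nonalgebraic, type over $A$. All other elements of $S$ are algebraic over $A$. Hence $S$ is strongly minimal, and $d(s/Y)=\MR(s/Y)$ for $s\in S$. By additivity the equality holds for tuples from $S$. By Lemmas~\ref{l:neighbours} and~\ref{l:alg}, neither $d(X/Y)$ nor $\MR(X/Y)$ changes if we replace the elements of $X\setminus S$ by their neighbours.
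\end{proof}

From now on $\Mmu$ is a large saturated model of $\Tmu$. Let $S_\mu$ be the structure on $S$ with the following relations. For each level of each $P_h$ we take the set of tuples which enumerate the neighbours of an element of this level. For any two levels of $P_h$ we take the set of pairs of such tuples coming from elements $x\prec y$.

\begin{corollary}\label{c:Smu}
The structure $S_\mu$ is strongly minimal, and $S_\mu^{\mathrm{eq}}=\Mmu^{\mathrm{eq}}$. Its language is finite if $n$ is finite, and countable otherwise.
\end{corollary}

\begin{proof}
The relations of $S_\mu$ are definable in $\Mmu$. By Lemma~\ref{l:neighbours}, identifying each $x\notin S$ with its set of neighbours interprets $\Mmu$ in $S_\mu$.
\end{proof}

The following is the usual argument of Lascar and Pillay.

\begin{lemma}\label{l:imaginaries}
Over any infinite set $S_0\subseteq S$, every imaginary is interalgebraic with a tuple from $S$.
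\end{lemma}

\begin{proof}
An imaginary $e$ has the form $f(\bar s)$ for a $\emptyset$-definable function $f$ on tuples from $S$. Choose the coordinates of a point of $f^{-1}(e)$ one after the other. The possible values of each coordinate form a nonempty finite or cofinite set, so it can be chosen algebraic over $S_0e$.
\end{proof}

We finally describe forking. For finite sets $C\subseteq Z\leq\Mmu$ and $X\subseteq Z$ we write $\tr X=\acl(CX)\cap Z$.

\begin{lemma}\label{l:forking}
\begin{enumerate}
\item We have $\tr X\leq\Mmu$ and $\delta(\tr X)=d(CX)$.
\item If $W,X,Y\subseteq Z$ and $X\ind_{CW}Y$, then $\tr{WX}\cap\tr{WY}=\tr W$, and $\tr{WX}\cup\tr{WY}$ is free and strong.
\item If $A$, $B$ and $A\cup B$ are finite and strong and $A\cup B$ is free, then $A\ind_{A\cap B}B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closure of $\tr X$ lies in both $Z$ and $\acl(CX)$, which gives 1. Since $d$ is Morley rank, the independence in 2.\ says that equality holds in Lemma~\ref{l:submod}.2. Similarly, 3.\ follows from Lemma~\ref{l:free}.1.
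\end{proof}

\section{Ampleness}

We use the definition from \cite{Pi,Ev}, in the form given in \cite{BMZ}. It is immaterial whether the tuples are real or imaginary, see \cite{BMZ}, Section~2.

\begin{definition}\label{d:ample}
A stable theory is \emph{$m$-ample} if there are a set $C$ and finite tuples $a_0,\ldots,a_m$ such that
\begin{enumerate}
\item $\acleq(Ca_0\ldots a_i)\cap\acleq(Ca_0\ldots a_{i-1}a_{i+1})=\acleq(Ca_0\ldots a_{i-1})$ for $0\leq i<m$;
\item $a_{i+1}\ind_{Ca_i}a_0\ldots a_{i-1}$ for $1\leq i<m$;
\item $a_0$ and $a_m$ are not independent over $C$.
\end{enumerate}
\end{definition}

By transitivity, 2.\ implies $a_{i+1}\ldots a_m\ind_{Ca_i}a_0\ldots a_{i-1}$.

\begin{theorem}\label{t:ample}
If $m+1\in H$, then $\Tmu$ is $m$-ample, and this is witnessed by a flag in $P_{m+1}$.
\end{theorem}

\begin{proof}
Put $h=m+1$. Let $M_0$ consist of a countably infinite set $S_0$ in the sort $S$ and a flag $a_0\prec\dots\prec a_m$ in $P_h$, without edges. On a nonempty flag, $\varphi_t$ is $p_t^j$ where $j$ is the highest level present. So flags are regular, and $\delta$ is strictly increasing on the finite subsets of $M_0$. Hence $M_0\in\Kmu$ and all its finite subsets are strong. By Proposition~\ref{p:models} we may assume that they are strong in $\Mmu$.

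We verify Definition~\ref{d:ample} with $C=S_0$. Condition~2 follows from Lemma~\ref{l:forking}.3. Condition~3 holds because $d(a_0/S_1)-d(a_0/S_1a_m)=q_hp_h>0$ for every finite $S_1\subseteq S_0$.

By Lemma~\ref{l:imaginaries} it suffices to check Condition~1 for real elements. So let $S_1\subseteq S_0$ be finite, put
\[U=S_1\cup\{a_0,\ldots,a_{i-1}\},\quad A=U\cup\{a_i\},\quad B=U\cup\{a_{i+1}\},\quad F=A\cup B,\]
and let $x\in\acl(A)\cap\acl(B)$. Put $\hat A=\cl(Ax)$ and $\hat B=\cl(Bx)$, so that $\delta(\hat A)=\delta(A)$ and $\delta(\hat B)=\delta(B)$. Since $\delta$ is strictly increasing on $M_0$, we have $\hat A\cap F=A$ and $\hat B\cap F=B$. By Lemma~\ref{l:submod}.3 the unions $\hat A\cup F$ and $\hat B\cup F$ are free and strong. Put $W=\hat A\cap\hat B$. Then $W\cap F=U$, and $W\cup F=(\hat A\cup F)\cap(\hat B\cup F)$ is strong with $\delta(W\cup F)=\delta(F)$.

We claim that $W\cup F$ is free. Let $w\in W\setminus U$. The freeness of $\hat A\cup F$ and $\hat B\cup F$ excludes edges from $w$ to $a_{i+1}$ and to $a_i$. It also excludes $a_{i+1}\prec w$, because no element of $A$ lies above $a_{i+1}$. It then excludes $a_i\prec w$, because the only element of $B$ above $a_i$ is $a_{i+1}$. If $w\prec a_i$, then an element of $B$ lies in between, and it belongs to $U$. If $w\prec a_{i+1}$, then an element of $A$ lies in between. Either it belongs to $U$, or $w\prec a_i$ and the previous case applies. This proves the claim.

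By Lemma~\ref{l:free} we get $\delta(W)=\delta(U)$. As $x\in W$, it follows that $x\in\acl(U)$.
\end{proof}

For the negative results we first dispose of imaginaries and infinite bases.

\begin{lemma}\label{l:reduce}
Let $a_0,\ldots,a_m$ be finite tuples and $C$ a small set in $\Mmu^{\mathrm{eq}}$. There are real tuples $a'_0,\ldots,a'_m$ and a finite real set $C'$ such that $\MR((a'_i)_{i\in I}/C')=\MR((a_i)_{i\in I}/C)$ for all $I\subseteq\{0,\ldots,m\}$, and such that the $a'_i$ witness $m$-ampleness over $C'$ if the $a_i$ do so over $C$.
\end{lemma}

\begin{proof}
Add to $C$ an infinite set $S_0\subseteq S$ independent from $Ca_0\ldots a_m$. This preserves the ranks. It preserves Condition~1 by \cite{BMZ}, Fact~2.1, which states that in a stable theory $\acleq(X)\cap\acleq(Y)=\acleq(W)$ and $V\ind_WXY$ imply $\acleq(VX)\cap\acleq(VY)=\acleq(VW)$. By Lemma~\ref{l:imaginaries} we may now assume that $C$ and $\bar a=a_0\ldots a_m$ are real. Choose a finite $C'\subseteq C$ with $\bar a\ind_{C'}C$. The ranks are again unchanged. Condition~1 descends to $C'$ because $\acleq(C'\bar a)\cap\acleq(Cu)=\acleq(C'u)$ for every subtuple $u$ of $\bar a$. Conditions 2 and 3 depend only on the ranks.
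\end{proof}

As in \cite{Te} and \cite{MT}, we bound the degree of ampleness by extracting a flag from a witness.

\begin{theorem}\label{t:notample}
If $n$ is finite, then $\Tmu$ is not $(n+1)$-ample.
\end{theorem}

\begin{proof}
Let $m\geq2$ and let $a_0,\ldots,a_m$ witness $m$-ampleness over $C$. We find a flag with $m+1$ elements, which shows that $m\leq n$. By Lemma~\ref{l:reduce} we may assume that everything is real and $C$ is finite. We use Lemma~\ref{l:forking} with $Z=\cl(Ca_0\ldots a_m)$, and we may assume $C=\tr\emptyset$. Put
\[A_i=\tr{a_i},\qquad L_i=\tr{a_0\ldots a_i},\qquad R_i=\tr{a_i\ldots a_m}.\]
Then $L_i\cap R_i=A_i$, and $L_i\cup R_i$ is free and strong. So $Y=\cl(A_0\cup A_m)$ lies in every $L_i\cup R_i$.

\medskip\noindent
{\bf Claim 1:} $A_i\cap A_{i+1}=C$ for $i<m$.

For $i=0$ this is Condition~1. For $i>0$, Condition~1 gives $A_i\cap A_{i+1}\subseteq L_{i-1}\cap R_{i-1}=A_{i-1}$, and we conclude by induction.

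\medskip\noindent
{\bf Claim 2:} $Y\cap L_{m-1}=A_0$.

Let $x\in Y\cap L_i$ with $1\leq i\leq m-1$. Then $x$ is algebraic over $Ca_0a_m$ and over $Ca_0\ldots a_i$. Since $a_m$ and $a_i$ are independent over $Ca_0\ldots a_{i-1}a_{i+1}$, it is algebraic over the latter set. By Condition~1 we get $x\in L_{i-1}$. The claim follows by descending induction on $i$.

\medskip\noindent
{\bf Claim 3:} $\supp(Y/A_0)\not\subseteq C$.

Otherwise $Y=A_0\otimes_CY'$ with $Y'=C\cup(Y\setminus A_0)$, by (\ref{e:split}). Since $C\leq A_0$, the set $Y'$ is strong. It contains $A_m$, because $A_0\cap A_m\subseteq A_0\cap L_1\cap R_1=C$. So $a_0\ind_Ca_m$ by Lemma~\ref{l:forking}.3, contrary to Condition~3.

\medskip
By Claim~3 there are $x_0\in A_0\setminus C$ and $y\in Y\setminus A_0$ which are joined by an edge or of which one covers the other in $Y$. By Claim~2 we have $y\in R_i\setminus L_i$ for $1\leq i\leq m-1$, and by Claim~1 we have $x_0\in L_1\setminus R_1$. As $L_1\cup R_1$ is free, there is no edge between $x_0$ and $y$. Assume that $y$ covers $x_0$ in $Y$. The other case is the same with all order relations reversed.

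Suppose that $1\leq i\leq m-1$ and that we have found $x_{i-1}\in A_{i-1}\setminus C$ with $x_0\preceq x_{i-1}\prec y$. By Claim~1 we have $x_{i-1}\in L_i\setminus R_i$. Since $L_i\cup R_i$ is free, there is $x_i\in A_i$ with $x_{i-1}\prec x_i\prec y$. Moreover $x_i\notin C$, because $C\subseteq Y$ and $y$ covers $x_0$ in $Y$. In this way we obtain the flag $x_0\prec\dots\prec x_{m-1}\prec y$.
\end{proof}

For $n=\infty$, fields cannot be excluded by a bound on ampleness. Hrushovski \cite{Hr1} excludes groups by a count of predimensions which relies on flatness. The following variant uses only that our relations are binary.

\begin{theorem}\label{t:nogroup}
The theory $\Tmu$ interprets no infinite group.
\end{theorem}

\begin{proof}
Suppose that $G$ is an interpretable group of Morley rank $g\geq1$. Let $a,b,c$ be independent generic elements over a set $C$ defining $G$, and put $u=ab^{-1}$, $v=bc^{-1}$ and $w=ac^{-1}=uv$. Over $C$, each of these six elements has rank $g$, and:
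\begin{itemize}
\item $u$, $v$ and $w$ are algebraic over $ab$, $bc$ and $ac$ respectively;
\item the triples $(a,b,c)$, $(a,b,v)$, $(b,c,u)$ and $(a,c,u)$ are independent;
\item $u,v,w$ are pairwise independent, and each is algebraic over the other two.
\end{itemize}
These are statements about ranks. So by Lemma~\ref{l:reduce} we may assume that they hold for six real tuples over a finite real set $C$. We use Lemma~\ref{l:forking} with $Z=\cl(Cabcuvw)$.

The set $\tr{ab}\cup\tr{bc}$ is strong. Its intersection with $\tr{ac}$ is strong and contains $Cac$, so it has the same predimension as $\tr{ac}$. By Lemma~\ref{l:submod}.3 the set $V=\tr{ab}\cup\tr{bc}\cup\tr{ac}$ is strong. By the independences above, $\tr{uv}$ meets $\tr{ab}$, $\tr{bc}$ and $\tr{ac}$ in $\tr u$, $\tr v$ and $\tr w$ respectively. Hence
\[W=V\cap\tr{uv}=\tr u\cup\tr v\cup\tr w\]
is strong, and $\delta(W)=d(Cuv)=d(C)+2g$.

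On the other hand, any two of $\tr u,\tr v,\tr w$ have a free and strong union and intersect in $\tr\emptyset$. Since freeness is a condition on pairs of elements, $W$ is the free amalgam of $\tr u\cup\tr v$ and $\tr w$ over $\tr\emptyset$. So $\delta(W)=d(C)+3g$ by Lemma~\ref{l:free}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take the theory of $S_\mu$, with $n$ finite for the first part and $n=\infty$ for the second. By Corollary~\ref{c:Smu} it is strongly minimal, has a language of the required size, and has the same imaginaries as $\Tmu$. So Theorems~\ref{t:ample}, \ref{t:notample} and~\ref{t:nogroup} apply to it. Replacing the elements of the flag in Theorem~\ref{t:ample} by their neighbours gives a witness consisting of tuples from $S_\mu$.
\end{proof}

\end{document}
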